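\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{sublem}{Lemma}[thm]
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\aCH}{\widehat{\operatorname{CH}}}
\newcommand{\adeg}{\widehat{\operatorname{deg}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hb}{\overline H}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}

\title[Hodge index theorem on toric schemes]
{Hodge index theorem for arithmetic cycles of every codimension on toric schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
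\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a regular scheme, projective and flat over $\ZZ$ of relative
dimension $d\ge1$, and let $\aCH^p(X)_\RR$ be its arithmetic Chow group of
cycles with real coefficients \cite{GS1,GS2}. We write $\Hb$ both for a smooth
Hermitian line bundle $(H,k)$ and for its arithmetic first Chern class. We call
$\Hb$ \emph{positive} if $H$ is ample and the Chern form of $k$ is K\"ahler. It
is \emph{arithmetically ample} if, in addition, every horizontal subvariety has
positive height. Gillet and Soul\'e \cite{GS2} predicted that every ample $H$
carries some metric with the two properties below. A finer form of their
conjecture (see \cite{Ta}) specifies the metrics.

\begin{conj}
Let $\Hb$ be arithmetically ample and $n=d+1-2p\ge0$.
\begin{enumerate}
\item[(a)] Multiplication by $\Hb^n$ is a bijection
$\aCH^p(X)_\RR\to\aCH^{d+1-p}(X)_\RR$.
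\item[(b)] If $0\ne x\in\aCH^p(X)_\RR$ and $x\Hb^{n+1}=0$, then
$(-1)^p\adeg(x^2\Hb^n)>0$.
\end{enumerate}
\end{conj}

For $p=1$, Moriwaki \cite{Mo} proved (b) and the injectivity in (a), extending
the theorem of Faltings \cite{Fa} and Hriljac \cite{Hr}. Yuan and Zhang
\cite{YZ} extended his inequality to products of different adelic line bundles,
still for $p=1$. In higher codimension, K\"unnemann \cite{Ku} treated projective
spaces, and Kresch and Tamvakis \cite{KT} treated Grassmannians of lines with the
invariant metric. On cellular schemes, such as toric ones, (a) and (b) are known
after the metric is multiplied by a sufficiently small constant \cite{KM,Ta}.
Takeda \cite{Ta} points out that it is difficult to compare this constant with
the one that gives arithmetic ampleness.

In this note we prove the whole conjecture on toric schemes, together with its
mixed version. By a \emph{toric scheme} we mean $X=X_\Sigma\otimes O_K$, where
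$X_\Sigma$ is the smooth projective $\ZZ$-scheme attached to a fan $\Sigma$ and
$K$ is a number field. \emph{The metrics are not assumed to be invariant under
the torus.}

\begin{thmA}
Let $X$ be a toric scheme, let $n=d+1-2p\ge0$, and let $\Hb_0,\dots,\Hb_n$ be
arithmetically ample Hermitian line bundles on $X$.
\begin{enumerate}
\item Multiplication by $\Hb_1\cdots\Hb_n$ is a bijection
$\aCH^p(X)_\RR\to\aCH^{d+1-p}(X)_\RR$.
\item If $0\ne x\in\aCH^p(X)_\RR$ and $x\Hb_0\Hb_1\cdots\Hb_n=0$, then
\[(-1)^p\adeg(x^2\Hb_1\cdots\Hb_n)>0.\]
\end{enumerate}
\end{thmA}

So on toric schemes Moriwaki's theorem holds under his hypothesis in every
codimension, with bijectivity in place of injectivity. We do not settle the
conjecture for arbitrary $X$.

Theorem A is deduced from a sharp lower bound. For positive $\Hb$, let $e(\Hb)$
be the supremum of the $c\in\RR$ with the following property: for some $m$ with
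$H^m$ very ample, $H^0(X_K,H^m_K)$ is spanned by sections in $H^0(X,H^m)$ of
supremum norm at most $\exp(-mc/[K:\QQ])$. If $\Hb$ is arithmetically ample,
Zhang's theorem \cite[Theorem 4.2 and Corollary 4.8]{Zh1} says that for large $m$
the group $H^0(X,H^m)$ has a basis of sections of supremum norm less than $1$.
Hence $e(\Hb)>0$ in that case.

\begin{thmB}
Let $X$ be a toric scheme, let $n=d+1-2p\ge1$, and let $\Hb_1,\dots,\Hb_n$ be
positive, with Chern forms $\omega_1,\dots,\omega_n$. Suppose that the curvature
form $\omega(x)$ of $x\in\aCH^p(X)_\RR$ satisfies
$\omega(x)\wedge\omega_1\wedge\dots\wedge\omega_n=0$. Then
\[
(-1)^p\adeg(x^2\Hb_1\cdots\Hb_n)\ \ge\ \sum_{i=1}^n e(\Hb_i)\,v_i,
\qquad v_i=(-1)^p\Big(x_K^2\cdot\prod_{j\ne i}H_{j,K}\Big).
\]
The intersection numbers $v_i$ are positive unless the class $x_K$ of $x$ on the
generic fiber is zero.
\end{thmB}

The induction in \cite{Mo} cuts $X$ by a small section. For a metric without
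symmetry this leads out of the toric class, so we argue differently. The left
side of Theorem B is a sum of archimedean terms, and we show that each term is a
geodesically convex function of the metrics. We then bound it from below by
logarithms of principal minors of a matrix built from small sections, and apply
the product formula. For $p=0$ the convexity is familiar from the work of Zhang
\cite{Zh2} on heights and stability (see also Bost \cite{Bo}). The choice of the
minors is modeled on Kempf's optimal destabilizing flag \cite{Ke}. The squaring
map of the torus enters as it does in the theory of canonical metrics \cite{Ma}.

\section{Proof of Theorem B}

We put $dd^c=\frac{\ii}{2\pi}\partial\db$ and usually omit the sign $\wedge$.
The map $z:\aCH^p(X)_\RR\to\CH^p(X)_\RR$ is surjective. Its kernel consists of
the classes $a(\eta)$, where $\eta$ is a real $(p-1,p-1)$-form on $X(\CC)$
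compatible with complex conjugation. We have
\[
\omega(a(\eta))=dd^c\eta,\qquad x\cdot a(\eta)=a(\omega(x)\eta),\qquad
\adeg\,a(\eta)=\frac12\int_{X(\CC)}\eta ,
\]
the last formula being in top degree. The equations that we solve for $\eta$ are
linear, so compatibility with conjugation can be arranged by averaging whenever
it is needed.

We use the mixed Hodge--Riemann relations of Timorin \cite{Ti}.
\begin{quote}
(HR) Let $\omega_0,\dots,\omega_r$ be positive $(1,1)$-forms on $\CC^d$, where
$r=d-j-l\ge0$. Multiplication by $\omega_1\cdots\omega_r$ is a bijection
$\Lambda^{j,l}\to\Lambda^{d-l,d-j}$. If $0\neq\gamma\in\Lambda^{j,l}$ and
$\gamma\,\omega_0\cdots\omega_r=0$, then
\[(\ii)^{j-l}(-1)^{(j+l)(j+l-1)/2}\,\gamma\bar\gamma\,\omega_1\cdots\omega_r>0.\]
\end{quote}
The constant is $(-1)^p$ in bidegree $(p,p)$ and $(-1)^p\ii$ in bidegree
$(p-1,p)$. By Dinh and Nguy\^en \cite{DN}, the same statements hold for K\"ahler
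classes in the cohomology of a compact K\"ahler manifold. This gives the last
sentence of Theorem B.

We begin with two lemmas on a compact connected K\"ahler manifold $M$ of dimension
$d$. All $\omega_i$ denote K\"ahler forms, and $E^{j,l}$ is the space of smooth
$\partial\db$-exact $(j,l)$-forms. The first lemma is a smooth version of an
equation solved in \cite{DN}. For equal $\omega_i$, compare also \cite{Ku}.

\begin{lem}\label{divide}
Let $j,l\ge1$, $r=d+1-j-l\ge0$ and $\Omega=\omega_1\cdots\omega_r$.
Multiplication by $\Omega$ is a bijection $E^{j,l}\to E^{d+1-l,d+1-j}$. If the
$\omega_i$ and $\psi\in E^{d+1-l,d+1-j}$ depend smoothly on parameters, then the
equation $\partial\db\eta\wedge\Omega=\psi$ has a solution $\eta$ that does so
too.
\end{lem}

\begin{proof}
We may assume $r\ge1$. Let $\gamma\in E^{j,l}$ and $\gamma\Omega=0$. Stokes'
theorem gives $\int\gamma\bar\gamma\,\omega_2\cdots\omega_r=0$, so $\gamma=0$ by
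(HR). This proves injectivity.

Put $P\eta=\partial\db\eta\wedge\Omega$ for $(j-1,l-1)$-forms $\eta$, and fix a
background Hermitian metric. On forms of bidegree $(d+1-l,d+1-j)$ consider
\[\square=PP^*+T^2,\qquad T=\partial^*\partial+\db^*\db .\]
Let $w$ lie in the kernel of its symbol at a nonzero real covector
$\zeta+\bar\zeta$. Then $\zeta w=\bar\zeta w=0$, and $w$ is orthogonal to the
image of the symbol of $P$. The first condition gives $w=\zeta\bar\zeta w'$,
where $w'$ is a $(d-l,d-j)$-form on the hyperplane $\ker\zeta$. By (HR) on this
hyperplane, $w'$ is divisible by $\Omega$. So $w$ lies in the image of the symbol
of $P$, and $w=0$. Thus $\square$ is elliptic. Let $G$ be its Green operator.

For a closed form $\psi$, write $\psi=h+PP^*G\psi+T^2G\psi$ with
$h\in\ker\square$. The first two terms are closed and the third is orthogonal to
all closed forms, so the third is zero. Hence the space $Z$ of closed forms is
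the orthogonal sum of $\ker\square$ and $\operatorname{im}P$.

Let $h\in\ker\square$. The $(l-1,j-1)$-form $u=*\bar h$ satisfies
$\int P\eta\wedge u=0$ for all $\eta$, so $\partial\db u\wedge\Omega=0$. By
injectivity $\partial\db u=0$, that is, $h$ is orthogonal to
$E=E^{d+1-l,d+1-j}$. Since $\operatorname{im}P\subset E\subset Z$, we obtain
$\operatorname{im}P=E$ and $\ker\square=Z\cap E^\perp$. This kernel does not
depend on $\Omega$. Therefore $G$ depends smoothly on parameters, and we may take
$\eta=P^*G\psi$.
\end{proof}

\begin{lem}\label{sign}
Let $p\ge1$, $n=d+1-2p\ge0$ and $\Omega=\omega_1\cdots\omega_n$. Let $\beta$ be a
$(p-1,p)$-form such that $\beta\Omega$ is $\db$-exact and $\beta\Omega\omega_0$
is closed. Then
\[(-1)^p\ii\int_M\beta\bar\beta\,\Omega\ge0,\]
and equality implies $\beta\in E^{p-1,p}$.
\end{lem}

\begin{proof}
By the $\partial\db$-lemma, $\beta\Omega\omega_0$ is $\partial\db$-exact. Lemma
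\ref{divide} gives $\gamma\in E^{p-1,p}$ with $(\beta-\gamma)\Omega\omega_0=0$.
(For $p=1$ this holds with $\gamma=0$ for reasons of degree.) By Stokes' theorem,
replacing $\beta$ by $\beta-\gamma$ does not change the integral. Now apply (HR)
to $\beta-\gamma$ at each point.
\end{proof}

From now on $M=X_\Sigma(\CC)$. The ring $R^*=H^{2*}(M,\RR)$ is generated by toric
divisors, and it is the real Chow ring of the toric variety over any field
\cite[Chapter 5]{Fu}. The Chow group of a closed fiber of $X$ is spanned by orbit
closures. These are torsion in $\CH^*(X)$, because the class group of $K$ is
finite. Hence $\CH^*(X)_\RR=R^*$ for every $K$.

We now define the archimedean terms. Let $n=d+1-2p\ge1$. Fix very ample toric
line bundles $H_1,\dots,H_n$ on $X_\Sigma$, and a class $z\in R^p$ with
$zH_1\cdots H_n=0$. Give the $H_i$ positive reference metrics $|\cdot|_\circ$ that
are invariant under the compact torus. Denote the resulting classes by
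$\Hb_i^\circ$ and their Chern forms by $\omega_i^\circ$. Lift $z$ to
$x^\circ\in\aCH^p(X_\Sigma)_\RR$ with invariant curvature $\alpha^\circ$.

For a real $(p-1,p-1)$-form $\eta$ and a tuple
$\varphi=(\varphi_1,\dots,\varphi_n)$ of smooth real functions on $M$, put
\begin{gather*}
\alpha=\alpha^\circ+dd^c\eta,\qquad \omega_i=\omega_i^\circ+dd^c\varphi_i,\qquad
\Omega=\omega_1\cdots\omega_n,\qquad
\Omega^\circ=\omega_1^\circ\cdots\omega_n^\circ,\\
\Psi=\eta(\alpha^\circ+\alpha)\Omega^\circ+\alpha^2\sum_i\varphi_i\,
\omega_1\cdots\omega_{i-1}\omega^\circ_{i+1}\cdots\omega^\circ_n,\\
J(\eta,\varphi)=2\,\adeg\big((x^\circ)^2\Hb_1^\circ\cdots\Hb_n^\circ\big)+\int_M\Psi .
\end{gather*}
For $p=0$ we take $\eta=0$ throughout. The space $X(\CC)$ is a disjoint union of
copies of $M$ indexed by the embeddings $\sigma:K\to\CC$. If $x=x^\circ+a(\eta)$
and $\Hb_i=\Hb_i^\circ+a(\varphi_i)$ on $X$, so that
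$|\cdot|^2=|\cdot|^2_\circ e^{-\varphi_i}$, then expanding the product gives
\begin{equation}\label{global}
\adeg(x^2\Hb_1\cdots\Hb_n)=\frac12\sum_\sigma J(\eta_\sigma,\varphi_\sigma).
\end{equation}
Integration by parts gives
\begin{align}
J(\eta+\xi,\varphi)-J(\eta,\varphi)&=\int_M\xi\,(2\alpha+dd^c\xi)\,\Omega,
\label{vareta}\\
\frac{d}{ds}\Big|_{s=0}J(\eta,\varphi+s\dot\varphi)
&=\sum_i\int_M\dot\varphi_i\,\alpha^2\prod_{j\ne i}\omega_j .\label{varphi}
\end{align}

Call $\varphi$ \emph{admissible} if all $\omega_i$ are K\"ahler, and call $\eta$
\emph{adapted} to $\varphi$ if $\alpha\Omega=0$. Let $\varphi$ be admissible. As
$\alpha^\circ\Omega$ is exact, Lemma \ref{divide} shows that an adapted $\eta$
exists, that it can be chosen smoothly in families, and that $\alpha$ is unique.
By \eqref{vareta}, the number
\[F(\varphi)=(-1)^pJ(\eta,\varphi)\qquad(\eta\text{ adapted to }\varphi)\]
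is well defined, and the variation of $\eta$ does not contribute to its first
derivative. By (HR), $(-1)^p\alpha^2\prod_{j\ne i}\omega_j$ is a nonnegative
measure. Its mass is $v_i=(-1)^p(z^2\prod_{j\ne i}H_j)$. Integrating
\eqref{varphi} along a segment, we find for admissible $\varphi,\psi$ that
\begin{equation}\label{mono}
\sum_i v_i\inf(\varphi_i-\psi_i)\le F(\varphi)-F(\psi)
\le\sum_i v_i\sup(\varphi_i-\psi_i).
\end{equation}

Let $(\chi_u)_{u\in S_i}$ be the monomial basis of $H^0(X_\Sigma,H_i)$, and let
$S$ be the disjoint union of the $S_i$. Let $\mathcal P$ be the space of positive
definite Hermitian $S\times S$ matrices that are block diagonal for this
partition. Write $A\in\mathcal P$ as $C^*C$ with $C$ block diagonal, and put
\[
\varphi_i(A)=\log\sum_{u\in S_i}|(C\chi)_u|_\circ^2,\qquad f(A)=F(\varphi(A)).
\]
The tuple $\varphi(A)$ is admissible and independent of $C$. For $I\subset S$,
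let $A_I$ be the principal submatrix indexed by $I$. The main step of the proof
is the following inequality at a single place.

\begin{thm}\label{local}
There are numbers $c_I\ge0$, indexed by the nonempty subsets $I$ of $S$, such that
$\sum_I c_I|I|=\sum_i v_i$ and
\[f(A)\ge\sum_I c_I\log\det A_I\qquad\text{for all }A\in\mathcal P.\]
\end{thm}

\begin{proof}
We need two more properties of $F$.

\begin{sublem}\label{subh}
Let $\varphi(t)$, $t\in\CC$, be a smooth family of admissible tuples. Suppose that
the forms $\tilde\omega_i=\omega_i^\circ+dd^c\varphi_i$, computed on $M\times\CC$,
are semipositive. Then $F(\varphi(t))$ is subharmonic.
\end{sublem}

\begin{proof}
Choose a smooth family of adapted forms $\eta(t)$. On $M\times\CC$ put
$\tilde\alpha=\alpha^\circ+dd^c\eta$ and
$\tilde\Omega=\tilde\omega_1\cdots\tilde\omega_n$. The form $\Psi$, computed on
$M\times\CC$, satisfies $dd^c\Psi=\tilde\alpha^2\tilde\Omega$, because
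$(\alpha^\circ)^2\Omega^\circ=0$ for reasons of degree. So we must show that the
fiber integral of $(-1)^p\tilde\alpha^2\tilde\Omega$ is nonnegative. This is clear
for $p=0$, so let $p\ge1$.

Put $\tau=\ii\,dt\,d\bar t$. The real form $\tilde\alpha\tilde\Omega$ is closed
and $\db$-exact, and it restricts to zero on every fiber. Therefore
\[\tilde\alpha\tilde\Omega\equiv dt\,\psi+d\bar t\,\bar\psi\pmod\tau ,\]
where $\psi$ is closed and $\db$-exact on every fiber. By (HR) we can write
$\psi=\beta\Omega$ with a unique $(p-1,p)$-form $\beta$ on each fiber. Put
$\alpha'=\tilde\alpha-dt\,\beta-d\bar t\,\bar\beta$. Then $\alpha'\tilde\Omega$ is
divisible by $\tau$, and consequently
\[
\tilde\alpha^2\tilde\Omega=\alpha'^2\tilde\Omega+2\tau\,\ii\,\beta\bar\beta\,\Omega .
\]
By Lemma \ref{sign}, the fiber integral of the last term has the required sign.

It remains to show that $(-1)^p\alpha'^2\tilde\Omega\ge0$ at each point. For
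$\delta>0$ the forms $\tilde\omega_i+\delta\tau$ are positive. Their product
$\tilde\Omega_\delta$ satisfies $\alpha'\tilde\Omega_\delta=\tau\nu$ for a real
$(d-p,d-p)$-form $\nu$ on the tangent space of $M$. By (HR) there is a real
$(p-1,p-1)$-form $\gamma$ on this space with $\gamma\Omega\omega_1=-\nu\omega_1$.
Then
\[(\alpha'+\tau\gamma)\,\tilde\Omega_\delta\,(\omega_1+\tau)=0.\]
Now (HR) in dimension $d+1$ gives
\[0\le(-1)^p(\alpha'+\tau\gamma)^2\tilde\Omega_\delta
=(-1)^p\alpha'^2\tilde\Omega_\delta .\]
Let $\delta$ tend to $0$.
\end{proof}

Let $\rho:X_\Sigma\to X_\Sigma$ extend the squaring map of the torus. It has degree
$2^d$ and acts on $R^p$ by $2^p$. Moreover $\rho^*H_i=H_i^2$ and
$\rho^*\chi_u=\chi_u^2$. If a tuple $\psi$ corresponds to metrics $k_i$, let
$\psi'$ correspond to the metrics $(\rho^*k_i)^{1/2}$. Since $\rho$ is ramified,
$\psi'$ is not admissible, and we need a limit argument.

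\begin{sublem}\label{double}
Let $\psi$ and $\varphi$ be admissible, with $\psi$ invariant under conjugation.
Put $\varphi^s=(1-s)\psi'+s\varphi$. Then
$\lim_{s\to0^+}F(\varphi^s)=\frac12F(\psi)$.
\end{sublem}

\begin{proof}
Let $x=x^\circ+a(\eta)\in\aCH^p(X_\Sigma)_\RR$, with $\eta$ adapted to $\psi$.
Write $2^{-p}\rho^*x=x^\circ+a(\eta')$. Let $\alpha',\omega_i',\Omega'$ be the
forms attached to $(\eta',\psi')$. Then $\alpha'\Omega'=0$. Pulling back by $\rho$
multiplies $\adeg$ by $2^d$, and $2p+n=d+1$. So \eqref{global} gives
$J(\eta',\psi')=\frac12J(\eta,\psi)$.

Let $\eta_s$ be adapted to $\varphi^s$, with attached forms
$\alpha_s,\omega_{i,s},\Omega_s$. Clearly $J(\eta',\varphi^s)$ tends to
$J(\eta',\psi')$. It therefore suffices to prove that
$\Delta_s=J(\eta',\varphi^s)-J(\eta_s,\varphi^s)$ tends to $0$. Using
\eqref{vareta} and $\alpha_s\Omega_s=\alpha'\Omega'=0$, and then integrating by
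parts, we get
\begin{align*}
\Delta_s&=\int_M(\eta'-\eta_s)\,\alpha'\,(\Omega_s-\Omega')\\
&=s\sum_i\int_M(\varphi_i-\psi_i')(\alpha'-\alpha_s)\,\alpha'\,
\omega_{1,s}\cdots\omega_{i-1,s}\,\omega'_{i+1}\cdots\omega'_n .
\end{align*}
Measure all forms with the K\"ahler metric $\kappa_s=\omega_{1,s}$, for
$0<s\le\frac12$. The $\omega_i'$ are pullbacks by $\rho$ of K\"ahler forms, and
$\alpha'$ is the pullback of a smooth form. Hence there is a constant $C$,
independent of $s$, with
\[
C^{-1}\kappa_s\le\omega_{i,s}\le C\kappa_s,\qquad 0\le\omega_i'\le C\kappa_s,
\qquad|\alpha'|\le C .
\]
By (HR) and compactness, the first of these bounds yields
\[|\alpha_s|^2\kappa_s^d\le C'(-1)^p\alpha_s^2\,\omega_{2,s}\cdots\omega_{n,s}\]
with $C'$ independent of $s$. The right side has integral $C'v_1$, and
$\int\kappa_s^d$ is constant. Thus $\int(1+|\alpha_s|)\kappa_s^d$ is bounded, and
$\Delta_s=O(s)$.
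\end{proof}

We return to Theorem \ref{local}. The space $\mathcal P$ is a complete, simply
connected manifold of nonpositive curvature, in which $\dist(A,B)$ is the
Euclidean norm of the vector of logarithms of the eigenvalues of $B^{-1}A$. Its
geodesics are $A(s)=C^*e^{s\Lambda}C$, with $\Lambda$ real and diagonal. Since
\[\varphi_i(A(\operatorname{Re}t))
=\log\sum_{u\in S_i}|e^{t\Lambda_{uu}/2}(C\chi)_u|^2_\circ ,\]
Lemma \ref{subh} applies to this family. A subharmonic function of
$\operatorname{Re}t$ is convex, so $f$ is convex along geodesics. It is also
smooth, and it is Lipschitz by \eqref{mono}.

For $\theta\in\RR^S$, let $e^\theta$ be the diagonal matrix with entries
$e^{\theta_u}$, and put $g(\theta)=f(e^\theta)$. For $\psi=\varphi(e^{2\theta})$ we
have
\[
\psi_i'=\frac12\log\sum_{u\in S_i}e^{2\theta_u}|\chi_u|_\circ^4
\le\varphi_i(e^\theta).
\]
So Lemma \ref{double} and \eqref{mono} give $g(2\theta)\le2g(\theta)$. Convexity
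gives $g(2\theta)\ge g(\theta)+\langle\nabla g(\theta),\theta\rangle$. Hence
\begin{equation}\label{euler}
g(\theta)-\langle\nabla g(\theta),\theta\rangle\ge0 .
\end{equation}

Fix $r>0$ and put $h(A)=f(A)+\dist(A,1)^2/(2r)$. Along any geodesic of unit speed
we have $h''\ge1/r$. So $h$ has a unique minimum point $D$, and
\begin{equation}\label{prox}
h(A)\ge h(D)+\dist(A,D)^2/(2r)\qquad(A\in\mathcal P).
\end{equation}
The compact torus acts on $\mathcal P$ through conjugation by diagonal unitary
matrices. This action preserves $h$, because $\alpha^\circ$ and the reference
metrics are invariant. Hence it fixes $D$. The characters occurring in each block
are distinct, so $D=e^\theta$ is diagonal. Put $\mu=\nabla g(\theta)$. Minimality
gives $\theta=-r\mu$, and \eqref{mono} gives $\mu_u\ge0$ and
$\sum_u\mu_u=\sum_iv_i$.

Number $S$ as $\{1,\dots,N\}$ so that $\mu_1\ge\dots\ge\mu_N$, and put
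$\mu_{N+1}=0$. Define $c_I=\mu_j-\mu_{j+1}$ for $I=\{1,\dots,j\}$, and $c_I=0$ for
all other $I$. Then $\sum c_I|I|=\sum v_i$. Put $b(A)=\sum c_I\log\det A_I$.

Let $\lambda_1\ge\dots\ge\lambda_N$ be the logarithms of the eigenvalues of
$D^{-1/2}AD^{-1/2}$. A principal minor of size $j$ of a positive definite matrix is
at most the product of the $j$ largest eigenvalues. Thus
\[\lambda_1+\dots+\lambda_j\ge r(\mu_1+\dots+\mu_j)+\log\det A_{\{1,\dots,j\}} .\]
Multiplying by $\mu_j-\mu_{j+1}$ and summing, we get
$\langle\mu,\lambda\rangle\ge r|\mu|^2+b(A)$. Therefore
\[
\dist(A,D)^2=|\lambda|^2\ge2r\langle\mu,\lambda\rangle-r^2|\mu|^2
\ge r^2|\mu|^2+2r\,b(A).
\]
Since $h(D)=g(\theta)+r|\mu|^2/2$, the inequalities \eqref{prox} and \eqref{euler}
give
\[
f(A)+\frac{\dist(A,1)^2}{2r}\ \ge\ g(\theta)-\langle\mu,\theta\rangle+b(A)\ \ge\ b(A).
\]
The numbers $c_I$ depend on $r$ but not on $A$, and they are bounded. Let
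$r\to\infty$ along a sequence for which they converge.
\end{proof}

\begin{proof}[Proof of Theorem B]
Fix $e_i<e(\Hb_i)$. Taking products of sections, we find arbitrarily large $m$ such
that each $H^0(X_K,H^m_{i,K})$ has a basis of integral sections of supremum norm at
most $\exp(-me_i/[K:\QQ])$. We may take $m$ divisible by the class number of $K$.
Then $H_i^m$ is the pullback of a very ample toric line bundle on $X_\Sigma$.

Apply the construction above to the bundles $H_i^m$ and the class $z(x)$. The masses
are now $m^{n-1}v_i$. Write the chosen bases together as $C\chi$, where $C$ is a
block diagonal matrix over $O_K$ with $\det C\ne0$, and put
$A_\sigma=\sigma(C)^*\sigma(C)$. For each $I$, the columns of $C$ indexed by $I$ have
a nonzero maximal minor $q\in O_K$. The Cauchy--Binet formula gives
\[\prod_\sigma\det(A_\sigma)_I\ge\prod_\sigma|\sigma(q)|^2\ge1 .\]
So $\sum_\sigma f(A_\sigma)\ge0$ by Theorem \ref{local}.

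Let $\varphi_\sigma$ describe the given metrics on the $H_i^m$. The bound on the
sections implies
\[\varphi_{i,\sigma}\ge\varphi_i(A_\sigma)+\frac{2me_i}{[K:\QQ]}-\log|S_i| .\]
By hypothesis $x=x^\circ+a(\eta)$ with each $\eta_\sigma$ adapted to
$\varphi_\sigma$. Hence \eqref{global} and \eqref{mono} give
\[
m^n(-1)^p\adeg(x^2\Hb_1\cdots\Hb_n)=\frac12\sum_\sigma F(\varphi_\sigma)
\ge\sum_i m^{n-1}v_i\Big(me_i-\frac{[K:\QQ]}2\log|S_i|\Big).
\]
Here $|S_i|=O(m^d)$. Divide by $m^n$, let $m\to\infty$, and then let
$e_i\to e(\Hb_i)$.
\end{proof}

\section{Proof of Theorem A}

Put $L=\Hb_1\cdots\Hb_n$ and $\Omega=\omega_1\cdots\omega_n$, and let
$\epsilon=a(2/[K:\QQ])\in\aCH^1(X)_\RR$. The product of $\epsilon$ with a lift of
$w\in R^{j}$ does not depend on the lift, and we denote it by $\epsilon w$. We have
$\adeg(\epsilon w\cdot y)=(w\cdot y_K)$ for $y$ of complementary codimension. So
$w\mapsto\epsilon w$ is injective by Poincar\'e duality. Moreover,
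\begin{equation}\label{flat}
\{y\in\aCH^j(X)_\RR:\ \omega(y)=0\}=\epsilon R^{j-1}.
\end{equation}
Indeed, such a $y$ has $z(y)=0$, so $y=a(\eta)$ with $dd^c\eta=0$. By the
$\partial\db$-lemma we may take $\eta$ closed. Then $y$ is a sum of products
$a(c)\cdot y'$, with $c$ a locally constant function on $X(\CC)$ invariant under
conjugation. By Dirichlet's unit theorem, $a(c)\in\RR\epsilon$. This proves
\eqref{flat}.

\medskip
(2) For $p=0$ the assertion follows at once from Theorem B, so let $p\ge1$. By
\cite{DN}, multiplication by $H_0\cdots H_n$ is a bijection $R^{p-1}\to R^{d+1-p}$.
Hence we can write
\[z(x)=z_0+H_0z_1,\qquad z_0H_1\cdots H_n=0 .\]
The hypothesis on $x$ then gives $z_1H_0^2H_1\cdots H_n=0$. By Lemma \ref{divide},
$z_0$ and $z_1$ have lifts $x_0$ and $x_1$ with
\[\omega(x_0)\Omega=0,\qquad\omega(x_1)\omega_0^2\Omega=0 .\]
We take the lift of a zero class to be zero. In particular $x_0=0$ if $n=0$. Now
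$x-\Hb_0x_1=x_0+a(\eta)$ for some $\eta$, and taking curvatures shows that
$dd^c\eta\wedge\Omega\omega_0=0$. Square both sides, multiply by $L$, and use
$x\Hb_0L=0$. The result is
\begin{multline*}
(-1)^p\adeg(x^2L)=(-1)^p\adeg(x_0^2L)+(-1)^{p-1}\adeg(x_1^2\Hb_0^2L)\\
+\frac{(-1)^p\ii}{4\pi}\int_{X(\CC)}\db\eta\wedge\partial\eta\wedge\Omega .
\end{multline*}
The first two terms on the right are nonnegative by Theorem B. The third is
nonnegative by Lemma \ref{sign}, applied to $\beta=\db\eta$.

Suppose that the sum is zero. Since all $e(\Hb_i)$ are positive, Theorem B gives
$z_0=z_1=0$. Lemma \ref{sign} gives $dd^c\eta=0$. By \eqref{flat}, $x=\epsilon w$
with $w\in R^{p-1}$. Then $x\Hb_0L=0$ means $wH_0\cdots H_n=0$, so $w=0$. This
contradicts $x\ne0$.

\medskip
(1) We may assume $n\ge1$. Injectivity follows from (2). Let
$y\in\aCH^{d+1-p}(X)_\RR$. Multiplication by $H_1\cdots H_n$ maps $R^p$ onto
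$R^{d+1-p}$, so modulo the image of $L$ we may assume that $\omega(y)$ is exact. By
Lemma \ref{divide} we may further assume that $\omega(y)=0$. It thus suffices to show
that the image of $L$ contains $\epsilon R^{d-p}$.

Let $V=\{x\in\aCH^p(X)_\RR:\omega(x)\Omega=0\}$. This space contains
$\epsilon R^{p-1}$, which is killed by $z$. By Lemma \ref{divide}, $z$ maps $V$ onto
the kernel of $R^p\to R^{d+1-p}$. Therefore
\[\dim V\ge\dim R^{p-1}+\dim R^p-\dim R^{d+1-p}=\dim R^{d-p}.\]
By \eqref{flat}, $L$ maps $V$ into $\epsilon R^{d-p}$. This map is injective, so it
is surjective. \qed

\section{Variants of Theorem B}

Small sections entered the proof only through a lower bound for principal minors. So
arithmetic ampleness can be replaced by a weaker condition. For a positive $\Hb$ on a
toric scheme, consider the following property, stated in the notation of Section~1 for
a single block.
\begin{quote}
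$(*)$ Some power $H^m$ is a very ample toric line bundle whose metric satisfies
$\varphi_\sigma\ge\varphi(A_\sigma)$ for all $\sigma$, where the $A_\sigma$ are
positive definite and $\prod_\sigma\det(A_\sigma)_I>1$ for all nonempty $I$.
\end{quote}

\begin{thm}
Theorem A holds for all positive $\Hb_0,\dots,\Hb_n$ with property $(*)$.
\end{thm}

\begin{proof}
Replace each $\Hb_i$ by the power given by $(*)$. A principal minor of a block
diagonal matrix is a product of principal minors of the blocks. So \eqref{global},
\eqref{mono} and Theorem \ref{local} show that the left side of Theorem B is
nonnegative, and that it is positive when $x_K\ne0$. This is all that Section 2 uses
from Theorem B.
\end{proof}

The proof of Theorem B shows that arithmetic ampleness implies $(*)$. The converse
fails. On $\mathbb P^1_\ZZ$, the metric on $\mathcal O(1)$ given by
$A=\left(\begin{smallmatrix}4&19/5\\19/5&4\end{smallmatrix}\right)$ has property
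$(*)$, but the point $(1:-1)$ has height $\frac12\log\frac25<0$.

Next we show that the bound in Theorem B is optimal for every class.

\begin{prop}
Fix very ample toric line bundles $H_1,\dots,H_n$, a class $z\in R^p$ with
$zH_1\cdots H_n=0$, and real numbers $e_1,\dots,e_n$. There is a sequence of positive
metrics with $e(\Hb_i)\ge e_i$, and of lifts $x$ of $z$ as in Theorem B, along which
$(-1)^p\adeg(x^2\Hb_1\cdots\Hb_n)$ tends to $\sum_ie_iv_i$.
\end{prop}

\begin{proof}
After rescaling the metrics we may assume that all $e_i$ are $0$. Put
$\psi^m_i=\frac1m\log\sum|\chi|_\circ^2$, where $\chi$ runs over the monomial basis of
$H^0(X_\Sigma,H_i^m)$. These monomials have norm at most $1$, so $e(\Hb_i)\ge0$. Both
$\psi_i^m$ and $(\psi^m)'_i$ converge uniformly to
$\max_{u\in S_i}\log|\chi_u|_\circ^2$. By Lemma \ref{double} and \eqref{mono},
$F(\psi^m)-\frac12F(\psi^m)$ tends to $0$. Now apply \eqref{global}.
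\end{proof}

The torus does not have to be split.

\begin{prop}
Theorem A holds for every smooth projective $O_K$-scheme $X$ that becomes a toric
scheme over $O_{K'}$ for some finite extension $K'/K$.
\end{prop}

\begin{proof}
The projection $\pi:X\otimes O_{K'}\to X$ is finite, flat and \'etale on the generic
fiber. Pullback by $\pi$ preserves arithmetic ampleness, and $\pi_*\pi^*=[K':K]$. Both
$\pi^*$ and $\pi_*$ commute with multiplication by the $\Hb_i$. So (1) and (2) descend
to $X$.
\end{proof}

We close with two questions. The first asks whether finitely many heights suffice.

\begin{ques}
Does Theorem A hold for positive $\Hb_i$ if one assumes only that the horizontal orbit
closures have positive height?
\end{ques}

The proofs of Lemmas \ref{divide}, \ref{sign} and \ref{subh} make no use of the torus.
On a flag scheme a compact group acts irreducibly on the spaces of sections, and the
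missing ingredient is Lemma \ref{double}.

\begin{ques}
Does the inequality \eqref{euler} hold on every flag scheme, when $g$ is the
restriction of $f$ to the metrics invariant under this compact group?
\end{ques}

\end{document}
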